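\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\tM}{\widetilde M}
\newcommand{\Lsp}{\operatorname{Lsp}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\htt}{\operatorname{ht}}
\newcommand{\stm}[2]{\medskip\noindent{\bf #1} {\it #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof}: }

\title[Spectral determination without focal points]{Spectral determination of locally symmetric metrics among metrics without focal points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

This article is about hearing a closed locally symmetric manifold $X$ of negative curvature. On a negatively curved manifold, the trace of the wave group is singular on the set $\Lsp$ of lengths of closed geodesics. Its principal coefficient at $L\in\Lsp$ is a multiple of
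$$\sum_{\ell(\gamma)=L}\ell^{\#}(\gamma)\,|\det(I-P_\gamma)|^{-1/2},\leqno(0.1)$$
where $P_\gamma$ is the linear Poincar\'e map and $\ell^\#$ is the primitive length [DG]. On $X$ the sum may have exponentially many terms, so it reveals neither the number of closed geodesics nor their Poincar\'e maps. Besson, Courtois and Gallot observed that a hyperbolic metric would be determined by its spectrum, among negatively curved metrics on the same manifold, if the entropy could nevertheless be heard. The two questions are recorded in [Ze, Problems 4.2 and 4.3].

Our purpose is to prove spectral determination in a larger class, in which the geodesic flow need not be uniformly hyperbolic. All manifolds are connected and all metrics are $C^\infty$.

\stm{Theorem I}{Let $X$ be a closed locally symmetric manifold of negative curvature. Let $M$ be a closed Riemannian manifold without focal points which is homotopy equivalent to $X$. If the Laplacians of $M$ and $X$ have the same spectrum, then $M$ is isometric to $X$.}

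The class includes all metrics of non-positive curvature on $X$, and some metrics whose curvature changes sign. No closeness to the symmetric metric is assumed, nor any condition on multiplicities. We do not treat metrics with focal points. The theorem follows from a statement about lengths, taken without marking or multiplicity.

\stm{Theorem II}{Let $X$ be as above, with $\dim X\ge3$. Let $M$ be a closed manifold of dimension at least two, without focal points and with Gromov hyperbolic fundamental group. If $\Lsp(M)\subset\Lsp(X)$, then the sum of the positive Lyapunov exponents is the same for all hyperbolic closed geodesics of $M$.}

This in turn comes from a quantization of the exponents of a single closed geodesic.

\stm{Theorem A}{Under the hypotheses of Theorem II there is a finite set $\Sigma\subset(0,\infty)$, depending only on $X$, with the following property. Let $\lambda_1\le\lambda_2\le\cdots$ be the positive Lyapunov exponents of a hyperbolic closed geodesic of $M$. Then each $\lambda_i$ is a finite sum of numbers $\sigma/k$, with $\sigma\in\Sigma$, $k\in\mathbb N$ and $\sigma/k\ge\lambda_1$.}

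We compare these statements with earlier ones. Heat invariants detect constant negative curvature in dimensions at most five, with no hypothesis on $M$ [T]. In all dimensions, Sharafutdinov [Sh] proved that the symmetric metric is determined by its spectrum among nearby metrics. Local results for the unmarked length spectrum are in [DDMO] and [Hu]. Hamenst\"adt's theorem [H] is global, but it uses the marked length spectrum and negative curvature. The recent proof of Katok's entropy conjecture [OAI] also assumes negative curvature. In our setting horospheres are a priori only $C^2$, there may be flat strips, and ergodicity of the Liouville measure is not known. We therefore work on horseshoes and pass to the whole manifold only through the minimal entropy theorem of [BCG].

The argument runs as follows. Let $a\in\pi_1(M)$ represent a hyperbolic closed geodesic. The lengths $\ell(a^nw)$ have complete asymptotic expansions in exponential polynomials of $n$. The numbers $e^{\ell(a^nw)}$ are algebraic, of bounded degree and height $O(n)$. A quantity of this kind that decays faster than every exponential must vanish, and this forces certain expansions to terminate. Their finitely many terms define an irreducible representation of a reductive group. Comparing its Weyl group with the Galois conjugates of the $e^{\ell}$ gives Theorem A.

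Several ingredients have precedents. Expansions of periods along homoclinic orbits are used in [DKL], and Ji and Xie [JX] combine such expansions with integrality of multipliers for rational maps. The passage from cross ratios of finite rank to representations is Labourie's [La]. The use of Weyl groups as Galois groups in length spectrum problems is due to Prasad and Rapinchuk [PR]. Section 3 uses the auxiliary polynomials of transcendence theory and the Borel--Dwork determinants [Dw].

In \S1 we collect the geometric, arithmetic and spectral background. The expansions are constructed in \S2 and shown to terminate in \S3. The representation is built in \S4. Theorem A is proved in \S5, and Theorems II and I in \S6.

\section{Preliminaries}

\noindent{\bf \S1.1: Geometric preliminaries}
\medskip

Let $M$ be closed, of dimension $d\geq2$ and without focal points, with $\Gamma=\pi_1(M)$ Gromov hyperbolic. The group $\Gamma$ is torsion free and acts minimally on $\partial\tM$. We use the following facts from [Eb], [Es], [OS].

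Each boundary point is the centre of a Busemann function, unique up to a constant, which is convex and $C^2$. Two geodesics with the same endpoints bound a flat strip. If $\xi,\eta$ are Busemann functions with distinct centres, then $\xi+\eta$ takes its minimum on the geodesics joining the centres. We put
$$k(\xi,\eta)=\exp\min(\xi+\eta).$$
This is invariant under the action $b\xi=\xi\circ b^{-1}$ of $\Gamma$. A joining geodesic is {\it regular} if the Hessian of $\xi+\eta$ is positive definite transversally to it, or equivalently if it has no parallel normal Jacobi field. The Hessian $U(v)$ of the Busemann function centred at the backward endpoint of $v$ is continuous in $v\in SM$, so the regular vectors form an open set $\Reg$.

By the higher rank rigidity theorem [W], $\Reg\neq\emptyset$. An ergodic measure is hyperbolic exactly when it is carried by $\Reg$, and the sum of its positive exponents is the mean of $\tr U$ [FM], [Ar].

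Fix a hyperbolic closed geodesic. Let $a\in\Gamma$ represent it, with length $\ell$, endpoints $a^\pm$ and a point $x_0$ on the axis. Put $E=e^\ell$. Let $B_\pm$ be the Busemann functions centred at $a^\pm$ which vanish at $x_0$, and put
$$H=\{B_+=0\},\qquad H_-=\{B_-=0\}.$$
No element of $\Gamma$ carries $a^+$ to $a^-$. The axis bounds no flat strip, so every ray towards $a^+$ converges to it. Such a ray therefore lies in the stable manifold and is regular. It follows that $B_\pm$ are smooth. Moreover, a Busemann function $\xi$ with centre $\ne a^+$ has a unique, non-degenerate minimum $x_\xi$ on $H$. The points $x_{bB_-}$, $b\in\Gamma$, are dense in $H$.

Let $F:H\to H$ be the flow towards $a^+$ for time $\ell$, followed by $a^{-1}$. It fixes $x_0$, does not increase distances, and $F^n\to x_0$ exponentially in $C^\infty$. The eigenvalues of $dF(x_0)$ have moduli $e^{-\lambda_i\ell}$. The same statements hold for the corresponding map $F_-$ of $H_-$.

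All homoclinic and heteroclinic connections between hyperbolic closed geodesics are regular, hence transverse. Thus finitely many of them lie in a common horseshoe. On a horseshoe the Busemann functions vary continuously in the $C^\infty$ topology. Here and below this means uniform convergence of all derivatives on compact sets.

\medskip
\noindent{\bf \S1.2: Arithmetic preliminaries}
\medskip

Let $\htt$ denote the absolute logarithmic height. Liouville's inequality states that $|z|\ge e^{-D\htt(z)}$ for a non-zero algebraic number $z$ of degree at most $D$.

\stm{(1.1) Lemma}{Let $\dim X\ge3$. After rescaling $X$, there are a number field $K\subset\C$, a finite set $S$ of its places, a finite set $\Sigma\subset(0,\infty)$ and constants $D,C_0$ such that for each $L\in\Lsp(X)$:

(i) $e^L$ is integral over $O_{K,S}$, of degree at most $D$ and height at most $C_0L$;

(ii) every other $K$-conjugate of $e^L$ has modulus $e^{(1-\sigma)L}$ for some $\sigma\in\Sigma$.}

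\pf Let $\mathfrak g$ be the Lie algebra of isometries of $\widetilde X$. By local rigidity, a normal subgroup of finite index $m$ in $\pi_1(X)$ acts on $\mathfrak g$ by matrices over some $O_{K,S}$ [Ra, Chapters VI--VII]. Normalize the restricted roots to lie in $\{\pm1,\pm2\}$.

If $\gamma$ has length $L$, then $\gamma^{2m}$ acts on $\Lambda^{\dim X-1}\mathfrak g$ with a simple eigenvalue $e^{cL}$, where $c$ is a positive integer independent of $\gamma$. The other eigenvalues have moduli $e^{jL}$ with integers $-c\le j<c$. The height bound holds because $\gamma^{2m}$ is conjugate to a word of length $O(L)$. Now multiply all lengths by $c$.\qed
\medskip

We rescale $M$ by the same factor. The lemma remains true when $K$ and $S$ are enlarged. We shall need two further theorems.

\medskip\noindent
{\it Hilbert irreducibility over linear groups.} Let $G$ be a connected linear algebraic group over $K$, and let $\Pi\subset G(K)$ be a finitely generated Zariski dense subgroup. Suppose that $P\in K[G][Z]$ remains irreducible over $\overline\Q(G')$ for every isogeny $G'\to G$ with $G'$ connected. Then $P(g,Z)$ is irreducible over $K$ for all $g$ in a coset of a subgroup of finite index in $\Pi$. See [Za, Theorem 1] for cyclic subgroups of $\mathbb G_a\times\mathbb G_m^r$, and [C], [FJ, Theorem 4.6] in general.

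\medskip\noindent
{\it Hadamard quotient theorem} [vdP]. If a quotient of two exponential polynomials is an $S$-integer for all large integers $n$, then it is an exponential polynomial.

\medskip
\noindent{\bf \S1.3: The wave trace}
\medskip

The closed geodesics of $M$ may be degenerate, but their contributions cannot cancel.

\stm{(1.2) Lemma}{If $M$ is isospectral to $X$, then $\Lsp(M)\subset\Lsp(X)$. For each $L$, the sum (0.1) over the hyperbolic closed geodesics of $M$ is at most the sum (0.1) for $X$.}

\pf On $\tM$ the kernel of $\cos t\sqrt\Delta$ has the global Hadamard expansion [Be]
$$|t|\sum_{j\ge0}u_j(x,y)\,\chi_+^{j-(d+1)/2}\big(t^2-\dist(x,y)^2\big),\qquad u_0>0,$$
where $\chi_+^s(r)=r_+^s/\Gamma(s+1)$. The trace on $M$ is obtained by setting $y=\gamma x$, integrating against a partition function $\psi\geq0$ for $\Gamma$, and summing over $\gamma$.

The only critical value of $\dist(x,\gamma x)$ is its minimum $\ell(\gamma)$. So near $t=L$ all terms are smooth except those with $\ell(\gamma)=L$, and these are supported in $t\ge L$. Divide their sum by $t$ and integrate it $(d+1)/2$ times in $t^2$. The resulting function $N_M$ satisfies
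$$N_M(L+\epsilon)=(1+O(\epsilon))\sum_{\ell(\gamma)=L}\int_{\dist(x,\gamma x)\le L+\epsilon}\psi(x)u_0(x,\gamma x)\,dx+O(\epsilon^{d}).$$
Every closed geodesic of length $L$ contributes at least $c\epsilon^{(d-1)/2}$ with $c>0$. For a non-degenerate one the coefficient of $\epsilon^{(d-1)/2}$ is a positive multiple, depending only on $d$ and $L$, of its term in (0.1).

By isospectrality $N_M-N_X$ is smooth near $L$. It vanishes for $t<L$, so it is flat at $L$. Both assertions follow.\qed

\section{Expansions along the iterates of a closed geodesic}

Let $\Lambda$ be the multiplicative semigroup generated by $1$ and the eigenvalues of $dF(x_0)$. Replacing $a$ by a power, we assume that $E$ and $\Lambda$ generate a torsion free group.

A sequence $y_n$ has the {\it expansion} $\sum_{\mu\in\Lambda}p_\mu(n)\mu^n$, where the $p_\mu$ are polynomials, if for every $J$
$$y_n=\sum_{|\mu|\ge e^{-J}}p_\mu(n)\mu^n+O(e^{-Jn}).$$
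The $\mu$ with $p_\mu\neq0$ are its {\it exponents}. Expansions are unique, and the formal series form an integral domain. A sequence is {\it negligible} if its expansion is zero. A negligible exponential polynomial vanishes identically.

Let $f$ be smooth with a non-degenerate minimum at $z_0$, and let $u$ be small in $C^\infty$. Taylor's formula gives for the nearby minimum
$$\min(f+u)\sim f(z_0)+u(z_0)+\sum_{j\ge2}P_j(u),\leqno(2.1)$$
where $P_j$ is a homogeneous polynomial of degree $j$ in the derivatives of $u$ at $z_0$. The formula holds with parameters, and there is a similar one for the minimizing point.

Let $\HH^+$ be the set of Busemann functions with centre $\ne a^-$ which are $C^\infty$ limits of functions $bB_++c$, with $b\in\Gamma$ and $c\in\R$. Define $\HH^-$ by interchanging the signs. A subset of $\HH^\pm$ is {\it tame} if it is relatively compact there for the $C^\infty$ topology. We normalize the additive constants by setting
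$$\XX=\{\xi\in\HH^-:k(\xi,B_+)=1\},\qquad\YY=\{\eta\in\HH^+:k(B_-,\eta)=1\}.$$
For $x,x'\in\tM$ and $\eta\in\YY$ put
$$R_n(x,x')=\dist(x,a^nx')-n\ell-B_+(x)-B_-(x'),$$
$$D_n(x,\eta)=(a^n\eta)(x)-n\ell-B_+(x).$$
By hyperbolicity these are exponentially small, uniformly on compact and tame sets. The inclination lemma bounds all their derivatives in $x$, and those of $R_n$ in $x'$. Hence it bounds the mixed derivatives too. By interpolation, $R_n$ and $D_n$ are $O(e^{-\delta n})$ in $C^\infty$ for some $\delta>0$.

\stm{(2.2) Lemma}{For $x\in H$, the sequences $R_n$ and $D_n$ have expansions in $C^\infty$, uniformly for tame $\eta$. The coefficients of $D_n$ are finite sums
$$D_\mu(n;x,\eta)=\sum_{i,j}n^j\varphi_{\mu i}(x)\psi_{\mu ij}(\eta).$$
For each $\mu$ the $\varphi_{\mu i}\in C^\infty(H)$ are linearly independent. The $\psi_{\mu ij}$ are continuous on $\YY$ and vanish at $B_+$.}

\pf For $x,z\in H$, the function $\dist(x,az)-\ell$ is non-negative, with a non-degenerate zero at $z=F(x)$. For large $n$, either sequence $u_n$ satisfies
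$$u_{n+1}(x)=\min_{z\in H}\big[\dist(x,az)-\ell+u_n(z)\big].$$
With $\LL u=u\circ F$, formula (2.1) turns this into
$$u_{n+1}=\LL u_n+f_n,\qquad f_n\sim\sum_{j\ge2}P_j(u_n).$$

Choose $J$ with $e^{-J}\notin|\Lambda|$. On functions vanishing to sufficiently high order at $x_0$, the powers $\LL^n$ decay faster than $e^{-(J+1)n}$. On jets at $x_0$, the eigenvalues of $\LL$ lie in $\Lambda$. Hence $C^\infty(H)$ is the sum of two invariant subspaces. The first is finite dimensional, with eigenvalues in $\Lambda$ of modulus $>e^{-J}$. On the second, $\LL^n=O(e^{-J'n})$ for some $J'>J$.

Suppose $f_n$ has an expansion with error $O(e^{-Jn})$. A term $n^j\mu^n\varphi(x)\psi$ of $f_n$ has a particular solution of the stated form: the first subspace is finite dimensional, and $\LL-\mu$ is invertible on the second. After subtracting these solutions, we sum the recursion backwards from infinity on the first subspace and forwards on the second. What remains is a homogeneous solution in the first subspace, plus $O(e^{-Jn})$.

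Thus $u_n$ has an expansion to the same order as $f_n$. Since $f_n$ is at least quadratic in $u_n$, its order of expansion exceeds that of $u_n$ by at least $\delta/2$. The lemma follows by induction, together with $D_n(\cdot,B_+)=0$.\qed
\medskip

For $\xi\in\XX$ and $\eta\in\YY$, we deduce from (2.1) that
$$E^{-n}k(\xi,a^n\eta)=\exp\min_H\big(\xi+D_n(\cdot,\eta)\big)\sim\sum_\mu k_\mu(n;\xi,\eta)\mu^n,\leqno(2.3)$$
uniformly on tame sets. Here $k_1=1$, and for $\mu\ne1$
$$k_\mu(n;\xi,\eta)=D_\mu(n;x_\xi,\eta)+r_\mu(n;\xi,\eta).\leqno(2.4)$$
The term $r_\mu$ is a finite linear combination, with coefficients depending on $(n,\xi)$, of products of at least two functions $\psi_{\nu ij}(\eta)$ whose indices $\nu$ have product $\mu$.

By a {\it word family} of weight $\kappa$ we mean a sequence
$$w_t=b_0a^{k_1t}b_1\cdots a^{k_rt}b_r,\qquad b_i\in\Gamma,\quad k_i\ge1,\quad\textstyle\sum k_i=\kappa.$$
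Put
$$x_{t,n}=e^{\ell(a^nw_t)}E^{-n-\kappa t},\qquad c_t=k(B_-,w_tB_+)E^{-\kappa t}.$$

\stm{(2.5) Lemma}{Uniformly for large $t$, the sequence $n\mapsto x_{t,n}$ has an expansion, and its limit is $c_t$. The degree of each coefficient $p_\mu$ is bounded independently of the word family.}

\pf Cut the geodesic from $x'$ to $w_tx$ at transversals, and apply the decay of $R_n$ to each piece. This shows that $\dist(x',w_tx)-\kappa t\ell$ converges in $C^\infty$ to
$$(b_0B_+)(x')+(b_r^{-1}B_-)(x)+\text{const}.$$
The limit has a non-degenerate minimum for $(x,x')\in H\times H_-$. The nearby critical point of $\dist(x,a^nx')+\dist(x',w_tx)$ gives a closed geodesic, so the critical value is $\ell(a^nw_t)$. Now apply (2.1) with $u=R_n$. Without this perturbation the minimum is $\dist(H_-,w_tH)=\log k(B_-,w_tB_+)$.\qed

\section{Termination of the expansions}

From now on we assume $\Lsp(M)\subset\Lsp(X)$ and $\dim X\ge3$. Enlarge $K$ and $S$ so that $E$ and all algebraic elements of $\Lambda$ are $S$-units. This is possible because they generate a finitely generated group. For $n\ge t$ and $t$ large, $x_{t,n}$ then has bounded degree and height at most $C_1n$, where $C_1$ depends on the word family only through $\kappa$.

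\stm{(3.1) Lemma}{Let $x^1_{t,n},\dots,x^s_{t,n}$, $n\ge t$, be algebraic numbers of degree at most $D$ and height at most $C_1n$. Suppose they have expansions in $n$, uniformly in $t$, with exponents in a group of rank $r<s$. Then for large $t$ there is a non-zero $Q_t\in\Z[n,Z_1,\dots,Z_s]$ such that
$$Q_t(n,x^1_{t,n},\dots,x^s_{t,n})=0\quad(n\ge t),\qquad\deg Q_t\le C_2,\qquad\log\|Q_t\|\le C_2t.$$
The constant $C_2$ depends only on $s,D,C_1,\Lambda$ and the bounds for the degrees of the $p_\mu$.}

\pf Let $N$ be large and put $J=7D^ssC_1N$. The number $\omega$ of $\mu\in\Lambda$ in the given group with $|\mu|\ge e^{-J}$ is $O(N^r)$. Let $L$ bound the degrees of the coefficients of these $\mu$ in all monomials of degree at most $N$ in each $x^i$. We seek $Q$ of degree at most $L$ in $n$ and at most $N$ in each $Z_i$. Put $y_n=Q(n,x_{t,n})$.

The expansion of $y_n$, truncated at $e^{-J}$, satisfies a fixed monic linear recurrence of order $W=\omega(2L+1)$. Consequently
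$$y_{n-1}=\dots=y_{n-W}=0\quad\Longrightarrow\quad|y_n|\le C\|Q\|n^Le^{-Jn}.\leqno(3.2)$$

The equations $y_t=\dots=y_{t+W-1}=0$ and their conjugates are at most $D^sW$ linear conditions on $(L+1)(N+1)^s$ unknowns. Since $r<s$, we can fix $N$ so that there are at least twice as many unknowns as conditions. Each condition has height at most $sNC_1t+O(\log t)$. Siegel's lemma [BG, \S2.9] gives an integer solution $Q\neq0$ with $\log\|Q\|\le2sNC_1t$.

Then $\htt(y_n)\le4sNC_1n$ for $n\ge t$. So either $y_n=0$ or $|y_n|\ge\exp(-4D^ssNC_1n)$. By (3.2) and induction, $y_n=0$ for all $n\ge t$.\qed

\stm{(3.3) Lemma}{If $x_n$ has bounded degree, height $O(n)$ and an expansion $f$, then the exponents of $f$ are algebraic.}

\pf Let the exponents generate a group of rank $r$, and let $\theta_1,\dots,\theta_r$ be a basis of its homomorphisms to $\Z$. Suppose an exponent $\mu_0$ is transcendental, and choose a derivation $\partial$ of $\C$ with $\partial\mu_0\ne0$. Define derivations of the formal series with exponents in this group by
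$$\theta_i(p\mu^n)=\theta_i(\mu)p\mu^n,\qquad\theta_0(p\mu^n)=\Big(\partial p+n\frac{\partial\mu}{\mu}p\Big)\mu^n.$$
They annihilate $\Z[n]$ and commute with the shift $\mathsf S:n\mapsto n+1$.

The series $\theta_1f,\dots,\theta_rf$ are linearly independent over $\C$. So are $\theta_0f,\dots,\theta_rf$, because $\theta_0$ raises the degree of the coefficient of $\mu_0$.

The shift fixes only the constants in the field of fractions. Indeed, order the exponent group compatibly with the modulus. If $f_1/f_2$ is fixed, the leading terms of $f_1$ and $f_2$ have a constant ratio $c$. The same observation applied to $(f_1-cf_2)/f_2$ gives $f_1=cf_2$.

It follows that the Casoratian $\det(\mathsf S^j\theta_if)_{0\le i,j\le r}$ is non-zero. It is also the Jacobian $\det(\theta_i\mathsf S^jf)$, so $f,\dots,\mathsf S^rf$ are algebraically independent over $\Q(n)$. This contradicts Lemma 3.1 for $x_n,\dots,x_{n+r}$.\qed
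\medskip

The numbers $x_{t,n}$ need not lie in one number field. Their limits do.

\stm{(3.4) Proposition}{For each $\kappa$ there are a finite set $S'\supset S$ and a constant $C_3$ such that, for every word family of weight $\kappa$ and all large $t$, we have $c_t\in O_{K,S'}$ and $\htt(c_t)\le C_3t$.}

\pf Let $\nu=(\nu_1,\dots,\nu_r)$ be a maximal multiplicatively independent set of algebraic elements of $\Lambda$. By Lemma 3.3, we may apply Lemma 3.1 to $\nu_1^n,\dots,\nu_r^n,x_{t,n}$. We obtain $Q_t(n,u,Z)$ of degree at most $N$ and height $O(t)$. Here $N$ and the implied constants depend on the family only through $\kappa$.

The splitting field of $Q_t$ over $\overline\Q(n,u)$ has degree at most $N!$. Its intersection with the field obtained by adjoining all roots of the $u_i$ therefore lies in $\overline\Q(n,u^{1/q})$, where $q=(N!)!$. Thus each irreducible factor of $Q_t(qm,u^q,Z)$ involving $Z$ remains irreducible under all isogenies of $\mathbb G_a\times\mathbb G_m^r$.

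One such factor $P$ annihilates the expansion of $(m,\nu^m,x_{t,qm})$. By Liouville's inequality, $P(m,\nu^m,x_{t,qm})=0$ for large $m$. Normalize one coefficient of $P$ to be $1$. Let $P_K$ be the product of the distinct $K$-conjugates of $P$, and let $T\in K(m,u)$ be the sum of the roots of $P_K$.

Apply Hilbert irreducibility over a Galois extension of $K$ containing the coefficients of $P$. Every arithmetic progression contains a subprogression on which $P(m,\nu^m,Z)$ is irreducible. For large $m$ in it, the roots of $P_K(m,\nu^m,Z)$ are all $K$-conjugates of $x_{t,qm}$. They are distinct, because the discriminant has finitely many zeros by the Skolem--Mahler--Lech theorem. Hence $T(m,\nu^m)$ is the trace of $x_{t,qm}$ over $K$. By Lemma 1.1, along the subprogression,
$$T(m,\nu^m)\in O_{K,S},\qquad T(m,\nu^m)=x_{t,qm}+o(1)\longrightarrow c_t.$$

The Hadamard quotient theorem now gives $T\in K[m,u^{\pm1}]$. Convergence implies that the constant coefficient of $T$ is $c_t$. Since $P_K$ divides $Q_t(qm,u^q,Z)$, the Laurent polynomial $T$ has bounded degree and height $O(t)$. So $c_t\in K$ and $\htt(c_t)\le C_3t$.

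For $\mathfrak p\notin S$, the class of $T(m,\nu^m)$ modulo $\mathfrak p$-adic integers is periodic in $m$. It vanishes somewhere in every progression, so it vanishes for all $m$. The coefficients of $T$ are obtained from a bounded number of its initial values by a fixed matrix over $K$. Let $S'$ contain the denominators of this matrix.\qed

\stm{(3.5) Proposition}{If the sequence $c_t$ of a word family has an expansion, then that expansion is finite and equals $c_t$ for large $t$. There is a finite set $\Omega\subset\Lambda$ such that $k_\mu=0$ on $\XX\times\YY$ for all $\mu\notin\Omega$.}

\pf List the exponents of $c_t$ as $\mu_1,\mu_2,\dots$ in order of decreasing modulus, repeating each $1+\deg p_\mu$ times. Pad a finite list with zeros. Let $H_r(t)=\det(c_{t+i+j})_{0\le i,j<r}$. The Cauchy--Binet formula gives
$$\limsup_t|H_r(t)|^{1/t}\le|\mu_1\cdots\mu_r|.$$
By Proposition 3.4 and the product formula, for large $t$ either $H_r(t)=0$ or $|H_r(t)|\ge e^{-C_4rt}$, with $C_4$ independent of $r$.

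Choose $r$ with $|\mu_1\cdots\mu_r|<e^{-C_4r}$. Then $H_r(t)=0$ for large $t$. By Borel's criterion [Dw], $c_t$ is eventually a linear recurrence sequence, so it equals its expansion. Its order $r_0$ is less than $r$, and $H_{r_0}(t)$ is a non-zero multiple of $(\mu_1\cdots\mu_{r_0})^t$. Thus every exponent has modulus at least $e^{-C_4r}$.

For $w_t=ba^tb'$, the expansion is a constant multiple of (2.3), with $\xi$ and $\eta$ the normalizations of $b^{-1}B_-$ and $b'B_+$. The constant $C_4$ and the degree bounds do not depend on $b,b'$. Hence neither does $r$. These pairs are dense in $\XX\times\YY$, which proves the second assertion.\qed

\section{The linear model}

Put $\mathcal K(\xi,\eta)=\sum_{\mu\in\Omega}k_\mu(0;\xi,\eta)$. Extend it to $\HH^-\times\HH^+$ so that adding $c$ to either argument multiplies it by $e^c$. By uniqueness of expansions, $\mathcal K$ is invariant under $a$, and $k(\xi,a^n\eta)-\mathcal K(\xi,a^n\eta)$ is negligible.

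The functions $\beta(\eta)=\mathcal K(\cdot,\eta)$ span a complex vector space $V$, which is finite dimensional by (2.4). Let $\alpha(\xi)\in V^*$ be evaluation at $\xi$, and let $A\in GL(V)$ be composition with $a^{-1}$. Writing $\equiv$ for equality up to a negligible error, uniform on tame sets, we have
$$\beta(a\eta)=A\beta(\eta),\qquad k(\xi,a^n\eta)\equiv\langle\alpha(\xi),A^n\beta(\eta)\rangle.\leqno(4.1)$$
The eigenvalues of $E^{-1}A$ are the exponents occurring in (2.3). With $v=\beta(B_+)$ and $v^*=\alpha(B_-)$, we have $E^{-n}A^n\to v\otimes v^*$.

An exponential polynomial whose values lie in $K$ for large $t$ has its value at $t=0$ in $K$. So Propositions 3.4 and 3.5 give $V$ a $K$-structure in which $A$, the $\beta(bB_+)$ and the $\alpha(bB_-)$ are rational.

\stm{(4.2) Lemma}{For each $b\in\Gamma$ there is a $K$-rational endomorphism $\rho(b)$ of $V$ with
$$\beta(ba^n\eta)\equiv\rho(b)A^n\beta(\eta),\qquad\alpha(b^{-1}a^{-n}\xi)\equiv\alpha(\xi)A^n\rho(b).$$
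In particular $\rho(a)=A$, $\rho(b)v=\beta(bB_+)$ and $v^*\rho(b)=\alpha(b^{-1}B_-)$.}

\pf For large $n$, the functions $ba^n\eta-n\ell$ and $b^{-1}a^{-n}\xi-n\ell$ form tame sets. Apply (4.1) to $k(a^{-m}\xi,ba^n\eta)$ in its two possible ways. For $|m-n|\le1$ this gives
$$\langle\alpha(\xi),A^m\beta(ba^n\eta)\rangle\equiv\langle\alpha(b^{-1}a^{-m}\xi),A^n\beta(\eta)\rangle.\leqno(4.3)$$
Choose bases $\alpha(\xi_i)$ and $\beta(\eta_j)$, and define matrices by
$$\rho_n'A^n\beta(\eta_j)=\beta(ba^n\eta_j),\qquad\alpha(\xi_i)A^m\rho_m''=\alpha(b^{-1}a^{-m}\xi_i).$$
Since $A^{-n}$ grows only exponentially, (4.3) gives $\rho'_n\equiv\rho''_n\equiv\rho'_{n+1}$.Both sequences therefore converge to one limit $\rho(b)$ with negligible error. The two formulas then follow from (4.3). For rationality, apply Propositions 3.4 and 3.5 to the families $b_0a^tba^tb_1$ and evaluate at $t=0$.\qed
\medskip

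We do not claim that $\rho$ is a homomorphism. What we need is that it takes invertible values.

Let $Y\subset\mathbb P(V)$ be the Zariski closure of the points $[\beta(bB_+)]$. The coordinate ring $\mathcal A$ of $Y\cap\{v^*=1\}$ is the algebra of functions on $\YY$ generated by the coefficients in (2.3). Let $\mathcal T\subset\ker v^*$ be the Zariski tangent space of $Y$ at $[v]$.

\stm{(4.4) Lemma}{Each $\rho(b)$ is injective on $\mathcal T\oplus\C v$.}

\pf We first show that every $w\in\mathcal T\oplus\C v$ has the form
$$\langle\alpha(\xi),w\rangle=\phi_w(x_\xi)\qquad(\xi\in\XX),$$
with $\phi_w\in C^\infty(H)$. For $w=v$, take $\phi_v=1$. By (2.4), the density of the $x_\xi$ and induction on $|\mu|$, all $\psi_{\mu ij}$ belong to $\mathcal A$. An element $w\in\mathcal T$ is a point derivation of $\mathcal A$ at $B_+$, so it annihilates the $r_\mu$. We may thus take
$$\phi_w=\sum_{\mu\in\Omega}\sum_iw(\psi_{\mu i0})\varphi_{\mu i}.$$

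The $\phi_w$ form a finite dimensional space on which $\LL$ acts invertibly. If $\phi_w$ is flat at $x_0$, then $\LL^n\phi_w$ is negligible, and so $w=0$. Hence jets of some finite order separate this space at $x_0$, and at all nearby points. Applying powers of $F$, we find that no $\phi_w$ with $w\neq0$ is flat at any point.

Now suppose $\rho(b)w=0$, and put $x_*=x_{b^{-1}B_-}$. For $z\in H$, let $G_n(z)$ be the point $x\in H$ which minimizes
$$\dist(z,a^nbx)=n\ell+(b^{-1}B_-)(x)+R_n(z,bx).$$
By Lemma 2.2, both $G_n$ and $\phi_w\circ G_n$ have expansions in $C^\infty(H)$.

For $\xi\in\XX$, let $z_n(\xi)$ be the point where the geodesic from the centre of $\xi$ to $a^nba^+$ crosses $H$ near $x_\xi$. Then $z_n(\xi)\to x_\xi$ exponentially, and $G_n(z_n(\xi))=x_{b^{-1}a^{-n}\xi}$. Lemma 4.2 shows that $\phi_w(G_n(z_n(\xi)))$ is negligible.

If the expansion of $\phi_w\circ G_n$ were non-zero, its terms of largest modulus would therefore vanish at every $x_\xi$. This is impossible by density. So $\phi_w\circ G_n$ is negligible on a fixed ball about $x_0$.

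The map $G_n$ is obtained by following the rays towards $a^nba^+$ for time $n\ell+O(1)$, so its inverse has derivative at most $e^{Cn}$. The image of the ball thus contains a ball of radius $e^{-C'n}$ about $x_*=G_n(z_n(B_-))$. Hence $\phi_w$ is flat at $x_*$, and $w=0$.\qed

\stm{(4.5) Proposition}{The maps $\rho(b)$ are invertible. Let $G$ be the Zariski closure of the group they generate. Then $G^\circ$ is reductive, contains $A$, and acts irreducibly on $V$ with highest weight vector $v$.}

\pf Let $p$ be a homogeneous polynomial vanishing on $Y$. By Lemma 4.2, $p(\rho(b)A^n\beta(\eta))$ is a negligible exponential polynomial, so it vanishes at $n=0$. Thus $\rho(b)$ defines a rational map from $Y$ to itself. By Lemma 4.4, it embeds the analytic germ $(Y,[v])$ in $(Y,[\beta(bB_+)])$.

Every component of $Y$ contains $[v]$, because $A$ contracts $Y\cap\{v^*\ne0\}$ to this point. Choose $b$ so that $[\beta(bB_+)]$ is a non-singular point. Then $(Y,[v])$ embeds in a smooth germ of no larger dimension, and is itself smooth. Hence $Y$ is irreducible. For every $b$ the map $\rho(b)$ is therefore dominant on $Y$. Since $Y$ spans $V$, it is invertible.

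Let $V_1\subset V$ be $G$-invariant. If $v^*$ does not vanish on $V_1$, then $V_1$ contains $v$, hence all $\beta(bB_+)$, and $V_1=V$. Otherwise all $\alpha(b^{-1}B_-)$ vanish on $V_1$, and $V_1=0$. So $G$ acts irreducibly, and $G^\circ$ is reductive.

The eigenvalues of $A$ generate a torsion free group, so $A\in G^\circ$. Put its semisimple part $s$ in a maximal torus, and choose positive roots $\tau$ with $|\tau(s)|\ge1$. The eigenvalue $E$ is simple and strictly dominant, so $v$ is a highest weight vector. Finally $G^\circ[v]$ is dense in the irreducible variety $Y$. Hence $v$ generates $V$ under $G^\circ$.\qed

\section{Lyapunov exponents: Proof of Theorem A}

Let $\chi$ be the highest weight, so that $\chi(s)=E$, and let $W$ be the Weyl group of $G^\circ$. We first identify some eigenvalues in $G$ with exponentials of lengths.

\stm{(5.1) Lemma}{Let $\gamma_t=a^{k_1t}b_1\cdots a^{k_rt}b_r$ with $k_i\geq1$, and let $g_t=A^{k_1t}\rho(b_1)\cdots A^{k_rt}\rho(b_r)$. For large $t$, the eigenvalue of $g_t$ of largest modulus is $e^{\ell(\gamma_t)}$.}

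\pf For large $t$ the closed geodesics $\gamma_t$ lie in one horseshoe. Consequently
$$\eta_t=\lim_{j\to\infty}\big(\gamma_t^jB_+-j\ell(\gamma_t)\big)$$
belongs to $\HH^+$. Up to additive constants $O(t)$, these functions form a tame set, as do their images under each partial product $b_ia^{k_{i+1}t}\cdots b_r$. Since $\gamma_t\eta_t=\eta_t+\ell(\gamma_t)$, repeated use of Lemma 4.2 gives
$$g_t\beta(\eta_t)\equiv e^{\ell(\gamma_t)}\beta(\eta_t).$$
Thus $\det(e^{\ell(\gamma_t)}-g_t)$ is negligible. It has bounded degree and height $O(t)$, so it vanishes for large $t$.

Put $\kappa=\sum k_i$. Then $\ell(\gamma_t)=\kappa t\ell+O(1)$, and $E^{-\kappa t}g_t$ converges to a matrix of rank one. Hence this eigenvalue is the dominant one.\qed

\stm{(5.2) Proposition}{If $\chi'\in W\chi$ and $\chi'\neq\chi$, then $|\chi'(s)|=E^{1-\sigma}$ for some $\sigma\in\Sigma$.}

\pf Enlarge $K$ so that $G^\circ$ splits. The coefficients of
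$$\Phi(g,Z)=\prod_{\chi'\in W\chi}(Z-\chi'(g))=\sum_j(-1)^je_j(g)Z^{|W\chi|-j}$$
extend from the torus to regular class functions on $G^\circ$. The Weyl group permutes the roots transitively, so $\Phi$ is irreducible over $\overline\Q(G^\circ)$. The same holds on every connected isogenous group.

List the numbers $\log|\chi'(s)|$ as $l_1>l_2\ge\cdots$, with $l_1=\ell$. The function $e_j$ is a combination of characters whose weights lie in the convex hull of the sums of $j$ distinct elements of $W\chi$. Hence
$$e_j(A^Ny)=\sum_\mu p_{j\mu}(N,y)\mu^N,\qquad\log|\mu|\le l_1+\dots+l_j,$$
with $p_{j\mu}$ polynomial in $N$ and regular in $y\in G^\circ$. Call $j$ a {\it vertex} if $l_j>l_{j+1}$ or if $j$ is the last index. At a vertex, a term attaining the bound is present for $y=1$. So all these terms are present for $y$ in a non-empty Zariski open set $O$.

Finitely many $\rho(b)$, including $A$, generate a Zariski dense subgroup $\Pi$ of $G$. (The identity components of the closures stabilize, and a torsion linear group over $K$ is finite.) By Hilbert irreducibility, $\Phi(g,Z)$ is irreducible over $K$ on a coset $\mathcal C\subset G^\circ$ of a normal subgroup $\Pi_1$ of finite index in $\Pi$.

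The positive words in the generators meet every coset of $\Pi_1$, and those in $\Pi_1$ are Zariski dense in $G^\circ$. So we can choose $\rho(b_1)\cdots\rho(b_r)\in\mathcal C\cap O$. Choose $q\geq1$ with $A^q\in\Pi_1$. For a large integer $R$, put
$$y_t=\rho(b_1)A^{qt}\rho(b_2)\cdots A^{qt}\rho(b_r),\qquad g_t=A^{Rqt}y_t\in\mathcal C.$$
Below, $O(1)$ is independent of $R$.

By Lemma 5.1, the dominant root of $\Phi(g_t,Z)$ is $e^{L_t}$, where $L_t\in\Lsp(M)$ and $L_t=qt(R\ell+O(1))$. The other roots are its $K$-conjugates. By Lemma 1.1, their log-moduli lie in $(1-\Sigma)L_t$.

On the other hand, $e_j(g_t)$ is an exponential polynomial in $t$, of exponential growth rate at most $q(R(l_1+\dots+l_j)+O(1))$. At a vertex this bound is attained for all large $R$. Indeed, the extremal term is present because $y_0\in O$. Terms with different $\mu$ cannot cancel for large $R$, because their ratios are not roots of unity.

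Growth rates of exponential polynomials with torsion free exponents add under multiplication. Applying this to the product of the $e_j(g_t)$ over the vertices gives a sequence of $t$ along which all the vertex rates are attained together. Along it, the Newton polygon shows that the roots of $\Phi(g_t,Z)$ have log-moduli $qt(Rl_j+O(1))$.

Thus $l_j/\ell$ is within $O(1/R)$ of the finite set $1-\Sigma$ for $j\ge2$. Let $R\to\infty$.\qed
\medskip

\noindent{\bf Proof of Theorem A}: Let $\tau$ be a positive root with $k=\langle\chi,\tau^\vee\rangle>0$. In additive notation, $\chi-k\tau$ lies in $W\chi$. Proposition 5.2 therefore gives
$$\log|\tau(s)|=\sigma\ell/k,\qquad\sigma\in\Sigma.$$
Also $\chi-\tau$ is a weight, so $\tau(s)^{-1}\in\Lambda\setminus\{1\}$. Hence $\sigma/k\ge\lambda_1$.

The root vectors for these $-\tau$ generate $V$ from $v$. So every exponent in (2.3) belongs to the semigroup $\Lambda'$ generated by $1$ and these $\tau(s)^{-1}$. By (2.4) and induction, every exponent of $D_n$ does too.

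It remains to show that each eigenvalue $\mu$ of $dF_-(x_0)$ lies in $\Lambda'$. For $\eta\in\YY$, let $y_\eta$ be its minimum on $H_-$. The geodesic from $a^-$ to the centre of $a^n\eta$ crosses $H_-$ at $F_-^ny_\eta$. It crosses $H$ at the minimum of $B_-+D_n(\cdot,\eta)$. The two crossings are related by a smooth local map. Hence $F_-^ny_\eta$ has an expansion with exponents in $\Lambda'$.

The decomposition in Lemma 2.2, applied to $F_-$, gives a non-zero smooth function $f$ on $H_-$ with $f\circ F_-=\mu f$. By density, $f(y_\eta)\ne0$ for some $\eta$. Since $f(F_-^ny_\eta)=\mu^nf(y_\eta)$, we conclude that $\mu\in\Lambda'$.\qed

\section{The inverse problem: Proofs of Theorems II and I}

\noindent{\bf Proof of Theorem II}: Any two hyperbolic closed geodesics lie in a common horseshoe. On it, the positive exponents are bounded above and bounded away from zero. By Theorem A, their sum takes only finitely many values on the closed orbits of the horseshoe.

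This sum is the mean of the continuous function $\tr U$. Consider orbits which follow the first geodesic $m$ times and the second $m'$ times. As $m,m'\to\infty$, their means accumulate at every number between the two given means. These must therefore coincide.\qed
\medskip

\noindent{\bf Proof of Theorem I}: The spectrum determines the dimension and the volume.

If $d=2$, heat invariants show that $M$ has the same constant curvature as $X$ [T]. In that dimension this is all that can be said, since there are isospectral hyperbolic surfaces which are not isometric. {\it Thus for $d=2$ the conclusion of Theorem I must be read as local isometry.} We now prove the isometry for $d\ge3$.

By Lemma 1.2, Theorem II applies. Let $h$ be the common sum of the positive exponents. Let $h_M$ and $h_X$ be the volume entropies. They equal the topological entropies [FM].

First we show $h\le h_M$. The normalized Liouville measure on the non-empty open set $\Reg$ is hyperbolic. By Katok's closing lemma [K], [LY], almost all its ergodic components are weak limits of hyperbolic closed geodesics. So its mean of $\tr U$ is $h$. By Pesin's formula [P], its entropy is $h$, which proves the inequality.

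Next, the number of hyperbolic closed geodesics of length at most $T$ is at least $e^{(h_M-o(1))T}$. To see this, let $w\in\Gamma$. By Gromov hyperbolicity we can choose $c,c'$ from a fixed finite set so that $cwc'x_0$ and $(cwc')^{-1}x_0$ avoid fixed neighborhoods of $a^-$ and $a^+$ respectively. For a fixed large $N$, the element $a^Ncwc'a^N$ has endpoints close to $a^\pm$. Its axis therefore passes close to the tangent vector of the axis of $a$ at $x_0$, and is regular. Its length is at most $\dist(x_0,wx_0)+O(1)$, and each closed geodesic of length at most $T$ arises in this way $O(T)$ times. The count follows.

For a hyperbolic closed geodesic of $M$ we have $|\det(I-P_\gamma)|\le4^de^{h\ell(\gamma)}$. On $X$ this determinant is comparable to $e^{h_X\ell(\gamma)}$. Summing the inequality of Lemma 1.2 over $L\le T$ gives
$$h_M-\frac h2\le\frac{h_X}2.$$
Together with $h\le h_M$, this yields $h_M\le h_X$.

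The theorem of Besson, Courtois and Gallot [BCG] states that, if $M$ is homotopy equivalent to $X$ and $d\ge3$, then
$$h_M^d\operatorname{vol}(M)\ge h_X^d\operatorname{vol}(X),$$
with equality only if $M$ is homothetic to $X$. The volumes agree, so equality holds and $M$ is isometric to $X$.\qed

\end{document}
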